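# Intersections of regenerative sets and Lévy paths without density assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We decide when two independent perfect regenerative sets intersect, and we find the Laplace exponent of the intersection, with no assumption on their renewal measures. The main tool is a description of all points hit by an arbitrary additive Lévy process. It extends the Kesten–Bretagnolle theorem to any dimension and any number of time parameters. It also decides the existence of $k$-multiple points for every Lévy process.

## 1. Problems and results

Let $S_1,S_2$ be independent subordinators, possibly killed (sent to $+\infty$), neither of them compound Poisson. Their closed ranges $R_1,R_2$ are two arbitrary independent perfect regenerative sets. When is $R=R_1\cap R_2$ different from $\{0\}$, and what is its law? These questions were studied by Hawkes [H], Fitzsimmons, Fristedt and Maisonneuve [FFM], and Bertoin [B2, B3].

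The first question is a case of a point-hitting problem. Let $X_1,\dots,X_N$ be independent Lévy processes in $\mathbb R^d$, started at $0$, with $\mathbb Ee^{i\xi\cdot X_j(t)}=e^{-t\Psi_j(\xi)}$. Put
$$\mathfrak X(t)=\sum_{j=1}^N X_j(t_j),\qquad K(\xi)=\prod_{j=1}^N\operatorname{Re}\frac1{1+\Psi_j(\xi)}.$$
The problem is to determine
$$C=\{x:\ \mathbb P(\mathfrak X(t)=x\text{ for some }t\in(0,\infty)^N)>0\}.$$

### Best previous results

* For $N=d=1$, the set $C$ was found by Kesten [Ke] and Bretagnolle [Br].
* Yang [Y, Theorem 1.1] and Khoshnevisan and Xiao [KX, Theorem 1.1] proved that $C$ has positive Lebesgue measure exactly when $\int K<\infty$. To decide whether a *given* point lies in $C$, they assume that potential densities exist and satisfy positivity conditions ([Y, §2.2], [KX, Theorems 1.3–1.4]).
* For regenerative sets, Khoshnevisan and Xiao confirmed a conjecture of Bertoin under a density assumption. Yang [Y, Theorem 2.6] proved an integral test when one subordinator has an a.e. positive potential density. He calls this "the only known useful condition". The law of $R$ was known when one renewal measure has a sufficiently regular density [H, B2, B3].
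* The Hendricks–Taylor conjecture on multiple points was settled in [E, LRS, FS] for processes having a potential density $u$ with $u(0)>0$. Fourier versions, also under density assumptions, are in [Y, Theorem 2.4] and [LX].

To my knowledge, these problems were open without density assumptions, apart from the one-parameter point-hitting problem. We solve them in full.

### Regenerative sets

Write $\check\mu$ for the reflection of a measure $\mu$. Let $\Phi_j$ be the Laplace exponent of $S_j$, extended to $\operatorname{Re}z\ge0$. For $\lambda>0$ define
$$\mu_j^\lambda(B)=\mathbb E\int_0^\infty e^{-\lambda S_j(t)}1_B(S_j(t))\,dt,\qquad F^\lambda=\mu_1^\lambda*\check\mu_2^\lambda,$$
$$J(\lambda)=\int_{\mathbb R}\operatorname{Re}\frac1{\Phi_1(\lambda+i\xi)}\,\operatorname{Re}\frac1{\Phi_2(\lambda+i\xi)}\,d\xi .$$

**Theorem A.** *For any $\lambda>0$ the following are equivalent:*

1. *$\mathbb P(R\ne\{0\})>0$;*
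2. *$J(\lambda)<\infty$;*
3. *$\liminf_{\varepsilon\downarrow0}\varepsilon^{-1}F^\lambda([-\varepsilon,\varepsilon])<\infty$;*
4. *$F^\lambda$ has a bounded continuous density;*
5. *$R$ is almost surely perfect.*

*When they hold, $R$ is distributed as the closed range of the (possibly killed) subordinator with Laplace exponent*
$$\Phi(\lambda)=\frac1{J(\lambda/2)}.$$

In particular, a nontrivial intersection is never discrete. Section 5 gives an example in which $R$ is perfect although both renewal measures are singular.

### Points hit by additive Lévy processes

Let $e=(e_1,\dots,e_N)$ consist of independent mean-one exponential variables, independent of $\mathfrak X$. Let $U$ be the law of $\mathfrak X(e)$ and let $\Sigma=\operatorname{supp}U$. Define $C^*\supset C$ like $C$, but allowing any of the terms $X_j(t_j)$ to be replaced by $X_j(t_j-)$.

A *step process* is a compound Poisson process without drift, possibly zero. The vectors $\xi$ for which all the $\xi\cdot X_j$ are step processes form a subspace. Let $V$ be its orthogonal complement. Call $\mathfrak X$ *nondegenerate* if $V=\mathbb R^d$.

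In general, the projection of $X_j$ on $V^\perp$ is a step process. Hence $X_j=Y_j+Z_j$, where the step process $Z_j$ is the sum of the jumps not in $V$, and $Y_j$ is an independent $V$-valued Lévy process. The additive process $\mathfrak Y$ formed from the $Y_j$ is nondegenerate in $V$. Define $U_Y,\Sigma_Y$ from the $Y_j$ and $U_Z$ from the $Z_j$ as above. If $V=\{0\}$, integrals over $V$ count as finite and $\operatorname{int}_V\{0\}=\{0\}$.

**Theorem B.** *For every additive Lévy process, $C=C^*$.*

*(a) If $\mathfrak X$ is nondegenerate, then $C=\operatorname{int}\Sigma$ when $\int_{\mathbb R^d}K<\infty$, and $C=\emptyset$ otherwise.*

*(b) In general, $C=\{x:U_Z(x-\operatorname{int}_V\Sigma_Y)>0\}$ when $\int_VK<\infty$, and $C=\emptyset$ otherwise.*

This decides whether any $k$ independent Lévy processes, started from any given points $x_1,\dots,x_k$, have a common point at positive times with positive probability. Indeed, that event says that the additive process
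$$\Delta(t)=\big(X_j(t_j)-X_{j+1}(t_{j+1})\big)_{1\le j<k}\tag{1}$$
hits $(x_{j+1}-x_j)_{j<k}$. The kernel $K$ of $\Delta$ is $\prod_{j=1}^k\operatorname{Re}(1+\Psi_j(\eta_j-\eta_{j-1}))^{-1}$, where $\eta_0=\eta_k=0$.

### Multiple points

**Theorem C.** *Let $X$ be any Lévy process in $\mathbb R^d$, with exponent $\Psi$ and with $U,V$ as above ($N=1$). Let $k\ge2$. Then $X$ almost surely takes some value at $k$ distinct times if both of the following hold, and otherwise it almost surely does not:*

*(i) $\operatorname{supp}(U|_V)=V$;*

*(ii) $\displaystyle\int_{V^{k-1}}\prod_{j=1}^k\operatorname{Re}\frac1{1+\Psi(\eta_j-\eta_{j-1})}\,d\eta<\infty$, where $\eta_0=\eta_k=0$.*

*In particular, a nondegenerate $X$ has $k$-multiple points if and only if $U$ has full support and a density in $L^k(\mathbb R^d)$.*

### Method

We start from the device that Luks and Xiao [LX], building on Khoshnevisan and Xiao, use for double points of symmetric operator stable processes. An intersection is a zero of an auxiliary additive Lévy process, and it is detected by integrating a product of resolvent symbols.

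The new observation is that hitting even one point *forces* the absolute continuity that earlier work assumes. Cairoli's inequality turns hitting into quasi-invariance of $U$. An argument modelled on the Weil–Mackey converse to Haar's theorem [M] then produces Lebesgue measure. A second new ingredient, a sumset argument, rules out discrete intersections of regenerative sets.

## 2. Tools

Lebesgue measure is written $|\cdot|$, and $\sim$ denotes equivalence of measures. Probability spaces are complete, so hitting events are measurable. We use the following published results.

**(F1)** [Y, Theorem 1.1], [KX, Theorem 1.1]. For every additive Lévy process, $\mathbb E|\mathfrak X(\mathbb R_+^N)|>0$ if and only if $\int_{\mathbb R^d}K<\infty$.

**(F2)** Cairoli's inequality [C]. If $\mathcal F_t=\sigma(X_j(s):s\le t_j,\ j\le N)$ and $W\in L^2$, then $\mathbb E\sup_{t\in\mathbb Q_+^N}\mathbb E[W\mid\mathcal F_t]^2\le4^N\mathbb EW^2$.

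**(F3)** [R, Theorem 2.4.1]. A locally compact abelian group has an open subgroup topologically isomorphic to the product of some $\mathbb R^m$ and a compact group.

**(F4)** Raikov's inequality (see [Kn]). Nonempty compact subsets of $\mathbb R/\mathbb Z$ satisfy $|B+B'|\ge\min(1,|B|+|B'|)$.

**(F5)** [B1, Proposition I.15 and Theorem III.5]. A real Lévy process that is not a step process has an atomless $1$-potential measure. A subordinator with positive drift has a bounded renewal density, continuous on $[0,\infty)$, and it hits $x$ with probability tending to $1$ as $x\downarrow0$.

**(F6)** [FFM, B3]. The intersection of independent regenerative sets is regenerative. A regenerative set in which $0$ is a.s. not isolated is perfect. It is then the closed range of a possibly killed subordinator, whose Laplace exponent is unique up to a constant factor.

We also need three elementary remarks.

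**(R1)** If $\operatorname{Re}z,\operatorname{Re}z'\ge c>0$ and $|z-z'|\le M$, then $\operatorname{Re}(1/z)\le(1+M/c)^3\operatorname{Re}(1/z')$. So bounded changes of the exponents do not affect the convergence of our integrals.

**(R2)** We have $U*U\sim U$, because the sum of two independent copies of $e$ has a law equivalent to that of $e$. Thus $\Sigma$ is a closed semigroup. By right-continuity, it contains $0$ and almost surely all values of $\mathfrak X$.

**(R3)** Suppose $\int_{\mathbb R^d}K<\infty$. The convolution of the symmetrized laws of the $X_j(e_j)$ has Fourier transform $K$ and dominates $2^{-N}U$. Hence $U$ is absolutely continuous. Moreover,
$$\mathbb E\big|\mathfrak X([0,T]^N)\cap\bar B(0,r)\big|>0\qquad\text{for all }T,r>0.\tag{2}$$
To see this, cut the $j$th time axis successively whenever time $T$ has elapsed, or $X_j$ has moved more than $r/N$, since the previous cut. This partitions $\mathbb R_+^N$ into countably many half-open boxes. The range over each box is a translate of a copy of the range over the first box, which lies in the set in (2). Now apply (F1).

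**Lemma 1.** *Let $\nu$ be a probability measure on $\mathbb R^d$ that charges no affine hyperplane. Suppose there are a finite measure $\mu$ and a Borel set $A$ with $\nu(A)=1$ such that $\nu_y:=\delta_{-y}*\nu\ll\mu$ for all $y\in A$. Then $\nu$ is absolutely continuous.*

*Proof.* Let $\|\cdot\|$ be the total variation norm. For each finite signed measure $\kappa$, the function $y\mapsto\|\nu_y-\kappa\|$ is lower semicontinuous. Since $L^1(\mu)$ is separable, $y\mapsto\nu_y$ is a Borel map from $A$ to $L^1(\mu)$. By Lusin's theorem, it is continuous on a compact set $A_0\subset A$ with $\nu(A_0)>3/4$.

Let $G$ be the group $\mathbb R^d$ with the translation-invariant metric
$$\rho(x,y)=|x-y|+\|\nu_x-\nu_y\|.$$
It is a topological group. The set $A_0$ is compact in $G$, and hence so is $A_0-A_0$. If $\rho(0,z)<1/2$, then $\nu(A_0+z)>1/4$. So $A_0+z$ meets $A_0$, that is, $z\in A_0-A_0$. Therefore $G$ is locally compact.

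Apply (F3). The identity map $G\to\mathbb R^d$ is a continuous injective homomorphism. So the compact factor is trivial, and the factor $\mathbb R^m$ is mapped linearly. Thus $G$ has an open subgroup that is a linear subspace carrying its Euclidean topology.

Finitely many cosets of this subspace cover $A_0$. Since $\nu$ charges no hyperplane, the subspace is $\mathbb R^d$. Hence $\|\nu_z-\nu\|\to0$ as $|z|\to0$. The Gaussian mollifications of $\nu$ therefore converge to $\nu$ in total variation. ∎

**Lemma 2.** *Let $\nu$ be a finite absolutely continuous measure on $\mathbb R^d$ with $\nu*\nu\ll\nu$ and $0\in\Lambda:=\operatorname{supp}\nu$. Then $\nu*\nu$ is equivalent to Lebesgue measure restricted to $\operatorname{int}\Lambda$.*

*Proof.* Let $u$ be the density of $\nu$. The function $u*u$ is lower semicontinuous, so $Q=\{u*u>0\}$ is open. Its closure is $\operatorname{supp}(\nu*\nu)$, which equals $\Lambda$ by the two hypotheses. Also $u>0$ a.e. on $Q$.

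Clearly $Q\subset\operatorname{int}\Lambda$. Conversely, let $x\in\operatorname{int}\Lambda$. As $0\in\bar Q$, the open set $x-Q$ meets $\operatorname{int}\Lambda$, and hence meets $Q$. We have $u(y)u(x-y)>0$ for a.e. $y$ in the nonempty open set $Q\cap(x-Q)$. Thus $x\in Q$. ∎

## 3. Proof of Theorem B

For integers $T\ge1$, let $\Gamma_T=\sum_j\overline{X_j([0,T])}$. This compact set is the closure of the values of $\mathfrak X$ at the rational points of $[0,T]^N$. Put
$$H=\{x:\mathbb P(x\in\Gamma_T)>0\text{ for some }T\}.$$
The functions $x\mapsto\mathbb P(x\in\Gamma_T)$ are upper semicontinuous, so $H$ is Borel. By (R2), $H\subset\Sigma$.

**Step 1. If $x\in H$, then $\delta_x*U\ll U$.**

Let $f:\mathbb R^d\to[0,1]$ be continuous. Put
$$Uf(y)=\int f(y+z)\,U(dz),\qquad W=\int_{\mathbb R_+^N}e^{-\sum s_j}f(\mathfrak X(s))\,ds .$$
Then $0\le W\le1$, so $\mathbb EW^2\le\mathbb EW=Uf(0)$. Keeping only the times $s\ge t$ gives
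$$\mathbb E[W\mid\mathcal F_t]\ge e^{-\sum t_j}\,Uf(\mathfrak X(t)).$$
Since $Uf$ is continuous, on $\{x\in\Gamma_T\}$ the supremum of the left side over rational $t$ is at least $e^{-NT}Uf(x)$. By (F2),
$$\mathbb P(x\in\Gamma_T)\,\big(Uf(x)\big)^2\le4^Ne^{2NT}\,Uf(0).$$
Approximation in $L^1(U+\delta_x*U)$ extends this to indicators of Borel sets. The claim follows.

**Step 2. If $x\in C^*$, then $U(x-H)>0$.**

With positive probability, $x$ is attained (left limits allowed) at some $t$ with $t_j>e_j$ for all $j$. On that event, $x-\mathfrak X(e)\in\bigcup_T\Gamma'_T$, where the sets $\Gamma_T'$ are formed from the increments after $e$. These increments form a copy of $\mathfrak X$ independent of $\mathfrak X(e)$. Fubini's theorem gives the claim.

**Step 3. If $\mathfrak X$ is nondegenerate and $C^*\neq\emptyset$, then $\int K<\infty$.**

For $\xi\ne0$, some $\xi\cdot X_j(e_j)$ is atomless by (F5). By independence, so is $\xi\cdot\mathfrak X(e)$. Thus $U$ charges no affine hyperplane.

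Take $x\in C^*$, and let $\nu$ be the normalized restriction of $U$ to $A=x-H$. This is possible by Step 2. For $y\in A$, Step 1 gives $\delta_{x-y}*\nu\ll U$, that is,
$$\delta_{-y}*\nu\ll\delta_{-x}*U .$$
By Lemma 1, $\nu$ is absolutely continuous, and so $|H|>0$. Hence $\mathbb E|\Gamma_T|>0$ for some $T$.

The closure of $X_j([0,T])$ adds only countably many points, and $X_j(0)=0$. So $\Gamma_T$ is covered by countably many translates of $\mathfrak X(\mathbb R_+^N)$. By (F1), $\int K<\infty$.

**Step 4. If $\int_{\mathbb R^d} K<\infty$, then $C^*\subset\operatorname{int}\Sigma\subset C$.**

By (R2), (R3) and Lemma 2, $U$ is equivalent to Lebesgue measure restricted to $\operatorname{int}\Sigma$. If $x\in C^*$, Step 2 therefore gives
$$x\in H+\operatorname{int}\Sigma\subset\Sigma+\operatorname{int}\Sigma\subset\operatorname{int}\Sigma.$$
Conversely, suppose $\bar B(x,r)\subset\operatorname{int}\Sigma$. By independence of the increments after $e$, and by (2),
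$$\mathbb P\big(\mathfrak X(t)=x\text{ for some }t\ge e\big)=\mathbb E\,U\big(x-\mathfrak X(\mathbb R_+^N)\big)>0 .$$
So $x\in C$. This proves (a), together with $C=C^*$ in the nondegenerate case.

**Step 5. The general case.**

By (R1) and (a), the set $C_Y=C_Y^*$ associated with $\mathfrak Y$ equals $\operatorname{int}_V\Sigma_Y$ if $\int_VK<\infty$, and is empty otherwise.

Write $Z_j(t)=W_j(\pi_j(t))$, where $\pi_j$ is a Poisson process of positive rate and $W_j$ is an independent random walk, possibly zero. Put $W(n)=\sum_jW_j(n_j)$ for $n\in\mathbb N_0^N$. The measure $U_Z$ is a mixture, with positive weights, of the laws of the $W(n)$.

If $x\in C^*$, then for some $n$ the process $\mathfrak Y$ attains $x-W(n)$ at positive times, left limits allowed, with positive probability. By independence, $\mathbb P(x-W(n)\in C_Y)>0$. So $U_Z(x-C_Y)>0$.

Conversely, suppose $U_Z(x-C_Y)>0$. Then for some $n$ and $T$, with positive probability, $\mathfrak Y(t)=x-W(n)$ for some $t\in[1/T,T]^N$. Independently, with positive probability, $\pi_j=n_j$ throughout $[1/T,T]$ for every $j$. Hence $x\in C$. ∎

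## 4. Proof of Theorem A

### 4.1 The easy implications

We have $\operatorname{Re}\Phi_j(\lambda+i\xi)\ge\Phi_j(\lambda)>0$ and $|\Phi_j(\lambda+i\xi)-\Phi_j(i\xi)|\le\Phi_j(\lambda)$. By (R1), $J(\lambda)<\infty$ if and only if $\int K<\infty$ for the additive process $S_1(t_1)-S_2(t_2)$ with killing removed. In particular, condition 2 does not depend on $\lambda$.

This additive process is nondegenerate, and condition 1 implies $0\in C^*$. So Theorem B gives $1\Rightarrow2$. The implications $5\Rightarrow1$ and $4\Rightarrow3$ are immediate.

We drop the superscript $\lambda$ when it is fixed. The measure $G=(\mu_1+\check\mu_1)*(\mu_2+\check\mu_2)$ has Fourier transform equal to four times the integrand of $J$. Also
$$(\mu_1*\mu_2)([0,\varepsilon])\le\mu_1([0,\varepsilon])\,\mu_2([0,\varepsilon])\le F([-\varepsilon,\varepsilon]).$$
Therefore
$$G([-\varepsilon,\varepsilon])=2F([-\varepsilon,\varepsilon])+2(\mu_1*\mu_2)([0,\varepsilon])\le4F([-\varepsilon,\varepsilon]).\tag{3}$$
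Integrate $\varepsilon^{-1}(1-|x|/\varepsilon)_+$ against $G$. The Fourier transform of this function is nonnegative and tends to $1$. Parseval's identity, Fatou's lemma and (3) give $3\Rightarrow2$.

It remains to derive conditions 4 and 5 and the formula for $\Phi$ from condition 2.

### 4.2 Two lemmas

For $a\ge0$ and a compact interval $I$, possibly a single point, let
$$E(a,I)=\{(y_1,y_2):y_1,y_2\ge a,\ y_1-y_2\in I\}.$$
The set $(R_1\times R_2)\cap E(a,I)$ is closed and stable under coordinatewise minimum. If it is nonempty, it therefore has a least point $L=L(a,I)=(L_1,L_2)$. Put $w(L)=e^{-\lambda(L_1+L_2)}$, and $w(L)=0$ if the set is empty. By compactness,
$$w\big(L(a,[x-r,x+r])\big)\downarrow w\big(L(a,\{x\})\big)\qquad\text{as }r\downarrow0.\tag{4}$$

**Lemma 3.** *Almost surely on the event that $L$ exists, $L=(S_1(\tau_1),S_2(\tau_2))$ for unique times $\tau_1,\tau_2$. Given that event, the processes $S_j(\tau_j+\cdot)-L_j$ form a copy of $(S_1,S_2)$ independent of $L$. Consequently,*
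$$(\mu_1\otimes\mu_2)(E(a,I))=\mathbb E\big[w(L)\,F(I-L_1+L_2)\big].\tag{5}$$

*Proof.* First suppose there is no killing. Given $S_2$, the number $L_1$ is the first point of $R_1$ in the closed set
$$B=\{y_1:(y_1,y_2)\in E(a,I)\text{ for some }y_2\in R_2\}.$$
Let $T_n=\inf\{t\ge0:\operatorname{dist}(S_1(t),B)<1/n\}$. When $L$ exists, $S_1(T_n)\le L_1$ and $T_n$ increases to a finite limit $\tau_1$. Quasi-left-continuity gives $S_1(T_n)\to S_1(\tau_1)$. So $S_1(\tau_1)\in B$, and hence $S_1(\tau_1)=L_1$. The same argument applies to $S_2$. Uniqueness holds because the $S_j$ are strictly increasing.

Up to a null set, $\{\tau_1\le s,\tau_2\le t\}$ is the event that $(S_1(s'),S_2(t'))\in E(a,I)$ for some $s'\le s$ and $t'\le t$. This event, and the value of $L$ on it, depend only on the paths up to times $s$ and $t$. Round $(\tau_1,\tau_2)$ up to a dyadic grid, use independence of increments at each grid point, and let the mesh tend to $0$. Right-continuity gives the second assertion.

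Killing at independent exponential times preserves both assertions, by lack of memory. Finally, all pairs of times at which $(S_1,S_2)$ lies in $E(a,I)$ are coordinatewise at least $(\tau_1,\tau_2)$. This gives (5). ∎

**Lemma 4.** *Let $A\subset\mathbb R\setminus\{0\}$ be a Borel set accumulating at $0$ from both sides. Suppose $|A\cap(-\varepsilon,\varepsilon)|\ge\varepsilon/4$ for $0<\varepsilon<\varepsilon_0$. Then $0$ is a nonempty sum of at most $20$ elements of $A$, repetitions allowed.*

*Proof.* Put $d_\pm(\varepsilon)=\varepsilon^{-1}|(\pm A)\cap(0,\varepsilon)|$. These functions are continuous, and $\max(d_+,d_-)\ge1/8$ on $(0,\varepsilon_0)$. We claim that, after possibly replacing $A$ by $-A$, there is $z>0$ with $-z\in A$ and $d_+(z)>1/10$.

If $d_+-d_-$ has no zero in $(0,\varepsilon_0)$, we may assume it is positive there. Then any small $z>0$ with $-z\in A$ works.

Otherwise $d_+(\varepsilon)=d_-(\varepsilon)\ge1/8$ for some $\varepsilon$. Let $z_\pm=\sup((\pm A)\cap(0,\varepsilon))$; we may assume $z_+\le z_-$. Then $d_+(z_-)\ge1/8$, and we take $z\in-A$ close to $z_-$. This proves the claim.

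Choose a compact set $B\subset A\cap(0,z)$ with $|B|\ge z/10$. By (F4), its tenfold sumset in $\mathbb R/z\mathbb Z$ has full measure. Being compact, it is the whole circle. So $b_1+\dots+b_{10}=jz$ for some $b_i\in B$ and some integer $1\le j\le9$. Add $j$ copies of $-z$. ∎

### 4.3 Consequences of $J<\infty$

Assume condition 2. Then $G$ has a continuous density whose maximum is its value at $0$, namely
$$m=2J(\lambda)/\pi\in(0,\infty).$$
Hence $F$ has a density $f\le m$. Define
$$h(x)=\mathbb E\,w\big(L(0,\{x\})\big)\in[0,1],\qquad D=\inf(R\setminus\{0\}),\qquad D_a=\inf(R\cap[a,\infty)).$$
By (4), $h$ is upper semicontinuous.

**Step 1. A lower bound for $h$, uniform in $\lambda$.**

By (5), $F([x-r,x+r])\le2rm\,\mathbb E\,w(L(0,[x-r,x+r]))$. Lebesgue differentiation and (4) give $f\le mh$ a.e. Since $G([-\varepsilon,\varepsilon])/(2\varepsilon)\to m$, inequality (3) yields
$$\liminf_{\varepsilon\downarrow0}\frac1{2\varepsilon}\int_{-\varepsilon}^\varepsilon h(x)\,dx\ge\frac14.\tag{6}$$

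**Step 2. $D=0$ almost surely.**

If $S_1$ has positive drift, (F5) gives $\mathbb P(S_2(t)\in R_1)\to1$ as $t\downarrow0$, and so $D=0$ a.s. The same holds if $S_2$ has positive drift. We may therefore assume that both drifts vanish. Then $R_1$ and $R_2$ are Lebesgue null.

Let $A=\{x\ne0:h(x)\ge1/8\}$. By (6), $A$ has lower density at least $1/7$ at $0$. So it satisfies the measure hypothesis of Lemma 4.

Suppose $A\cap(-\delta,0)=\emptyset$ for some $\delta>0$. For $x>0$, let $O(x)=\inf(R_1\cap[x,\infty))-x$. Every solution of $y_1-y_2=x$ in $R_1\times R_2$ has $y_1\ge x$. So the strong Markov property of $S_1$ gives
$$h(x)\le\mathbb E\,h(-O(x)),$$
with $h(-\infty)=0$. For a.e. $x$ we have $O(x)>0$ a.s., and $\mathbb P(O(x)\ge\delta)\to0$ as $x\downarrow0$. Thus $h(x)\le1/8+o(1)$ as $x\downarrow0$ outside a null set. This contradicts (6). By symmetry, $A$ accumulates at $0$ from both sides.

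Lemma 4 now gives $x_1,\dots,x_n\in A$ with sum $0$ and $1\le n\le20$. Apply Lemma 3 successively with $a=0$ and $I=\{x_1\},\dots,\{x_n\}$. If all the least points exist, their sum is a point $(z,z)\in R_1\times R_2$. Here $z>0$, because $x_1\ne0$. Hence
$$\mathbb Ee^{-2\lambda D}\ge\prod_{i=1}^nh(x_i)\ge8^{-20}.$$
This holds for every $\lambda>0$, so $\mathbb P(D=0)>0$. Blumenthal's zero–one law gives $D=0$ a.s. By (F6), condition 5 holds.

**Step 3. $f$ has a continuous version.**

For $q>0$, put $\sigma_j=S_j(e_j/q)$ and
$$h_q(x)=\mathbb E\big[e^{-\lambda(\sigma_1+\sigma_2)}h(x-\sigma_1+\sigma_2)\big],$$
where the integrand is $0$ if either process has been killed. By the Markov property, $h_q(x)$ is the expected weight of the least solution of $y_1-y_2=x$ in $R_1\times R_2$ with $y_j\ge\sigma_j$. Hence $h_q\le h$. By Step 2,
$$h_q(0)=\mathbb E\exp(-2\lambda D_{\sigma_1\vee\sigma_2})\to1\qquad\text{as }q\to\infty.$$
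Also, $h_q$ is the convolution of the bounded function $h$ with a measure dominated by $q^2F$. That measure is finite and absolutely continuous, so $h_q$ is continuous. It follows that $h(x)\to1$ as $x\to0$.

Restarting at $L(0,\{x\})$ gives $F\ge h(x)\,\delta_x*F$. Using this for both $x$ and $-x$,
$$\|f-f(\cdot-x)\|_\infty\le m\big(1-\min\{h(x),h(-x)\}\big)\to0\qquad\text{as }x\to0 .$$
So mollifications of $f$ converge uniformly, and $f$ has a bounded continuous version $f_\lambda$. This is condition 4.

**Step 4. The Laplace exponent.**

Put
$$M^\lambda_\varepsilon(a)=(2\varepsilon)^{-1}(\mu_1^\lambda\otimes\mu_2^\lambda)\big(E(a,[-\varepsilon,\varepsilon])\big).$$
This is at most $m$. By (4), (5) and Step 3,
$$\lim_{\varepsilon\downarrow0}M^\lambda_\varepsilon(a)=f_\lambda(0)\,\mathbb Ee^{-2\lambda D_a}\qquad(a\ge0).\tag{7}$$

For $\varepsilon<a$ we have $(2\varepsilon)^{-1}(\mu_1*\mu_2)([0,\varepsilon])\le M^\lambda_\varepsilon(0)-M^\lambda_\varepsilon(a)$. Let $\varepsilon\downarrow0$ and then $a\downarrow0$. By (7) and Step 2, $(\mu_1*\mu_2)([0,\varepsilon])=o(\varepsilon)$. The equality in (3) now gives
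$$f_\lambda(0)=m/2=J(\lambda)/\pi.\tag{8}$$

Let $\theta>0$. Uniformly on $|y_1-y_2|\le\varepsilon$,
$$e^{-\theta(y_1+y_2)}=(1+O(\varepsilon))\Big(1-\int_0^\infty2\theta e^{-2\theta a}\,1_{\{y_1\wedge y_2\ge a\}}\,da\Big).$$
Integrate this over the strip against $(2\varepsilon)^{-1}\mu_1^\lambda\otimes\mu_2^\lambda$. By (7), (8) and dominated convergence,
$$J(\lambda+\theta)=J(\lambda)\Big(1-\int_0^\infty2\theta e^{-2\theta a}\,\mathbb Ee^{-2\lambda D_a}\,da\Big).\tag{9}$$

Let $\Phi$ be a Laplace exponent of $R$, and let $U_R$ be the corresponding renewal measure. The strong Markov property at first passage gives, for a.e. $a$,
$$\int_{[a,\infty)}e^{-2\lambda y}\,U_R(dy)=\frac{\mathbb Ee^{-2\lambda D_a}}{\Phi(2\lambda)}.$$
Integrating against $2\theta e^{-2\theta a}\,da$ shows that the bracket in (9) equals $\Phi(2\lambda)/\Phi(2\lambda+2\theta)$. Hence $J(\lambda)\Phi(2\lambda)$ does not depend on $\lambda$. Since $\Phi$ may be multiplied by any positive constant, the theorem follows. ∎

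## 5. An example with two singular renewal measures

We construct a pair satisfying the conditions of Theorem A for which neither renewal measure has an absolutely continuous part. Fix $\lambda=1$. Start with $S_1(t)=S_2(t)=t$, for which $\sup f=1/2$.

At stage $n$, modify $S_j$ with $j\equiv n\pmod 2$. Replace its drift term $vt$ by
$$a\,\Pi\big((v-a^2)t/a\big)+a^2t .$$
Here $\Pi$ is a new unit-rate Poisson process, and $a$ is a negative power of $2$ smaller than all earlier choices.

As $a\to0$, the new $\mu_j$ converges weakly to the old one, which is atomless. So the distribution functions converge uniformly. The other subordinator has positive drift. By (F5), the density of its measure $\mu_{3-j}$ is continuous on $[0,\infty)$ and vanishes at infinity, so it is a uniform limit of step functions. Therefore the new $f$ converges uniformly to the old one. Choose $a$ so small that $\sup f<1$ still holds and $(v-a^2)/a\ge1$.

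In the limit we obtain two driftless subordinators with infinite Lévy measures. The Laplace exponents converge, so the measures $F$ converge weakly. The limiting $F$ is thus dominated by Lebesgue measure. By Theorem A, $R$ is almost surely perfect.

Let $a$ be a jump size of the limiting $S_j$. Its larger jump sizes are multiples of $a$, and its smaller jumps have total mean speed $a^2$. Hence $|\Phi_j(1+2\pi i/a)-\Phi_j(1)|\le2\pi a$, and so
$$\int\big(1-\cos(2\pi x/a)\big)\,\mu_j(dx)\to0$$
as $a\to0$ through the jump sizes. Along a subsequence, $\cos(2\pi x/a)\to1$ for $\mu_j$-a.e. $x$. By the Riemann–Lebesgue lemma, the set of such $x$ is Lebesgue null. So both renewal measures are singular.

## 6. Proof of Theorem C

If $V=\{0\}$, then $X$ is a step process and the statement is trivial. Assume $\dim V\ge1$, and write $X=Y+Z$ as in Section 1. Absolute continuity below refers to Lebesgue measure on $V$.

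If $k$-multiple points occur with positive probability, they do so within some bounded time interval. By stationarity and independence of increments, they then occur almost surely, and at strictly positive times. So it suffices to decide when the probability is positive.

**Step 1. Condition (ii) holds if and only if $U_Y$ has a density in $L^k(V)$.**

By (R1), we may replace $\Psi$ in (ii) by the exponent $\Psi_Y$ of $Y$. The measure $\kappa=(U_Y+\check U_Y)/2$ has Fourier transform $\operatorname{Re}(1+\Psi_Y)^{-1}\ge0$. If $\gamma_\varepsilon$ is the centred Gaussian density on $V$ with variance $\varepsilon$, then
$$\int_V(\kappa*\gamma_\varepsilon)^k=c\int_{V^{k-1}}\prod_{j=1}^k(\hat\kappa\hat\gamma_\varepsilon)(\eta_j-\eta_{j-1})\,d\eta ,$$
with $c>0$ independent of $\varepsilon$. As $\varepsilon\downarrow0$, the right side stays bounded exactly when (ii) holds. The left side stays bounded exactly when $\kappa$, and equivalently $U_Y$, has a density in $L^k(V)$.

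**Step 2. Double points imply that $U_Y$ is absolutely continuous and that (i) holds.**

For each $t>0$, the law of $Z(t)$ is equivalent to $U_Z$. Hence
$$U\sim U_Y*U_Z,\qquad U|_V\sim U_Y*(U_Z|_V).\tag{10}$$
By (R2), $(U|_V)*(U|_V)\ll U|_V$. So $\operatorname{supp}(U|_V)$ is a closed semigroup. It contains $0$, because $U_Z(\{0\})>0$.

Suppose double points occur. Then for some fixed $s$, with positive probability, $X(t_1)=X(t_2)$ for some $0<t_1<s<t_2$. The processes
$$X'(r)=X(s+r)-X(s),\qquad X''(r)=X(s)-X((s-r)-)\quad(r<s)$$
are independent copies of $X$ on their time intervals. Moreover,
$$X(t_2)-X(t_1)=X'(t_2-s)+X''((s-t_1)-).$$
So $0\in C^*$ for the additive process formed from two copies of $X$.

That process has the same subspace $V$. Its associated measures are $U_Y*U_Y\sim U_Y$ and $U_Z*U_Z\sim U_Z$. By Theorem B, (R1) and (R3), the measure $U_Y$ is absolutely continuous and $U_Z(-\operatorname{int}_V\Sigma_Y)>0$.

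Choose $z\in\operatorname{supp}(U_Z|_V)$ with $-z\in\operatorname{int}_V\Sigma_Y$. By (10), $\operatorname{supp}(U|_V)$ contains $z+\Sigma_Y$, which is a neighbourhood of $0$ in $V$. Being a semigroup, it equals $V$.

**Step 3. Conclusion.**

By Steps 1 and 2, we may assume that $U_Y$ is absolutely continuous and that (i) holds. We must show that $k$-multiple points occur with positive probability exactly when (ii) holds. By (10) and Lemma 2, $U|_V$ is equivalent to Lebesgue measure on $V$.

We decouple pieces of the path, in the spirit of [LRS]. Fix $T>0$. With independent mean-one exponential variables $e_1,\dots,e_k$, put $s_1=e_1$ and $s_{j+1}=s_j+T+e_{j+1}$. Define
$$X_j(t)=X(s_j+t)-X(s_j)\quad(0\le t\le T),\qquad G_j=X(s_{j+1})-X(s_j+T).$$
These objects are independent, and each $G_j$ has law $U$. Let $\mathcal E_T$ be the event that the $k$ sets $X([s_j,s_j+T])$ have a common point. With $\Delta$ as in (1),
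$$\mathcal E_T=\big\{(G_j+X_j(T))_{j<k}\in\Delta([0,T]^k)\big\}.$$
Let $\Delta_Y$ be the $V^{k-1}$-valued additive process formed in the same way from the $Y$-parts of the pieces.

Suppose (ii) holds. By (2), $\Delta_Y([0,T]^k)$ has positive measure in $V^{k-1}$ with positive probability. Independently, with positive probability, the $Z$-parts of all the pieces vanish. Since $U|_V$ is equivalent to Lebesgue measure on $V$, conditioning on the pieces gives $\mathbb P(\mathcal E_T)>0$. The time intervals are disjoint, so $X$ has $k$-multiple points.

Suppose (ii) fails. By (F1), the range of $\Delta_Y$ is a.s. null in $V^{k-1}$. The range of $\Delta$ lies in countably many translates of it. By (10), $U^{\otimes(k-1)}$ charges no translate of a null subset of $V^{k-1}$. Hence $\mathbb P(\mathcal E_T)=0$ for every $T$.

On the other hand, given a path with a $k$-multiple point at positive times, $\mathcal E_T$ has positive conditional probability for all small rational $T$. So such paths have probability zero. The last assertion of the theorem follows from Step 1. ∎
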